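\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\Oh}{\widehat{\mathcal{O}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\wx}{\widetilde{x}}
\newcommand{\wX}{\widetilde{X}}
\begin{document}

\title{Exceptional specializations and ramification of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction : why exceptional specializations}

Murty and Zong \cite{MZ} study the simple reductions of an abelian variety through its monodromy, and their method rests on minuscule weights. The origin of these weights is tied to the following question.

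{\bf Question 1.1.} \emph{Let $A$ be an abelian variety over a number field $K$ and $p$ a prime number. Do the inertia groups at the places above $p$ generate an open subgroup of $\Gamma_p=\Gal(K(A[p^\infty])/K)$}?

Let $\g_A$ be the Lie algebra of $\Gamma_p$ and $G_p$ the identity component of its Zariski closure in $\mathrm{GL}(V_pA)$. Each place of $\Qb$ above $p$ gives a Hodge--Tate cocharacter of $G_p$, with weights $0$ and $1$, which determines the Lie algebra of inertia at that place \cite{Sen}. One expects these cocharacters to generate $G_p$. Pink (\cite{Pink}, 3.18) proved that a larger supply, the \emph{weak} Hodge cocharacters, generates $G_p$, and he deduced that the weights of $V_pA$ are minuscule. A positive answer to (1.1) would follow from the Mumford--Tate conjecture. It is also what the unramified Fontaine--Mazur conjecture (\cite{FM}, 5a) predicts for the representations built from $A$. We prove it for every $A$ and every $p$.

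{\bf Theorem 1.2.} \emph{The Lie algebras of the inertia groups at the places of $\Qb$ above $p$ span $\g_A$. In particular, a Galois subextension of $K(A[p^\infty])/K$ with finite ramification indices above $p$ is finite, and no proper $\Q_p$-subgroup of $G_p$ contains all the Hodge--Tate cocharacters.}

{\bf Corollary 1.3.} \emph{The maximal unramified subextension of $K(A_{\mathrm{tors}})/K$ is finite.}

If inertia missed a simple factor of $\g_A$, that factor would produce infinitely many abelian varieties of the same Faltings height, all isogenous to a power of $A$. Their fields of definition grow, so Northcott's theorem says nothing. We regard them instead as members of one family, and are led to compare the monodromy of a family with that of its fibres of small height and large degree.

Let $X\subset\mathbf{P}^N_K$ be a smooth geometrically connected locally closed subvariety, $h$ the absolute logarithmic height on $X(\Qb)$, and $f:\mathcal{X}\to X$ a smooth projective morphism. Let $V$ be a fibre of $R^if_*\Q_p$ and $\Pi$ the image of $\pi_1(X)$ in $\mathrm{GL}(V)$. The Galois group of a point $x\in X(\Qb)$ has an image $\Pi_x\subset\Pi$, defined up to conjugation. We call $x$ \emph{exceptional} if $\Pi_x$ is not open in $\Pi$.

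{\bf Question 1.4.} \emph{How are the exceptional points of height $\leq B$ distributed in $X$, when no bound is put on their degree}?

The answer is our second main result.

{\bf Theorem 1.5.} \emph{Suppose that one of the following holds }:

a) \emph{$f$ is an abelian scheme and $i=1$.}

b) \emph{The Zariski closure of the monodromy of $R^if_*\mathbf{R}$ on $X(\C)$ has no compact simple factor.}

\emph{Then there is a constant $C$ such that, for every $B\geq1$, the exceptional points $x\in X(\Qb)$ with $h(x)\leq B$ lie on a hypersurface of degree $\leq e^{CB}$ which does not contain $X$.}

\emph{Without} a) \emph{or} b)\emph{, the same conclusion holds for the points $x$ such that $H^i(\mathcal{X}_x)$ contains an algebraic class with infinite orbit under the geometric monodromy.}

For $i=2$ the last assertion bounds the locus where the Picard number jumps, in any smooth projective family.

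{\bf Corollary 1.6.} \emph{Under} a) \emph{or} b)\emph{, if $X$ is a curve, there are constants $c,c'>0$ such that every exceptional point satisfies}
\[h(x)\geq c\log[K(x):K]-c'.\]

Indeed, the conjugates of $x$ over $K$ are exceptional and have the same height. Consider for instance an abelian scheme over a curve with monodromy dense in $\mathrm{Sp}_{2g}$. A fibre whose degree exceeds a fixed exponential of its height has $G_p=\mathrm{GSp}_{2g}$. So it satisfies the Mumford--Tate conjecture at $p$, and by \cite{MZ}, 1.5 and 8.1, it has absolutely simple reduction at a set of places of positive density.

{\bf Remark 1.7.} The order of growth in (1.5) and (1.6) is optimal. In the Legendre family, a curve with complex multiplication by $\Z+n\Z[i]$, $n$ prime, is exceptional, has degree $\geq(n-1)/2$ and has height $O(\log n)$. We do not compute $C$. Nor do we prove the Mumford--Tate conjecture, from which Zywina \cite{Zy} deduced the expected density of simple reductions in general.

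The known general results on (1.4) bound the degree of the point. Over a fixed number field the exceptional points form a thin set (Serre, Noot \cite{Noot}), and on a curve there are finitely many of each degree (Cadoret--Tamagawa \cite{CT}). Masser \cite{Masser} put the fibres with extra endomorphisms on a hypersurface whose degree is polynomial in their height \emph{and} their degree. For Hodge generic points of bounded degree, see \cite{BBU}. Inequalities like (1.6) were known for isogeny classes of elliptic curves \cite{SU} and for singular moduli (Colmez; see \cite{Hab}).

Several ingredients of the proofs are borrowed. Averaging Hodge--Tate weights against purity and following heights through isogenies are due to Faltings \cite{Fal}. Kisin and Mocz \cite{KM} studied heights in a geometric isogeny class, assuming the Mumford--Tate conjecture. The approximation of Hodge--Tate periods at finite level comes from Scholze \cite{Sch2}. In \S2 we combine a determinant in the manner of \cite{BP} with a truncation modelled on Josefson's theorem \cite{Jos}. Xie and Yang \cite{XY} recently reproved Faltings' theorem by confining Galois stable sets of torsion points to $p$-adic tubes; our sets are confined in a tower of coverings.

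\section{A determinant}

2.1. Number fields lie in $\Qb\subset\C$. For a place $q$ of $\Q$, let $E_q$ be the set of embeddings $\Qb\to\C_q$, with its invariant probability measure. The sign $\int$ without a domain means $\sum_q\int_{E_q}$. For $z\in\C_q^d$ put $\lambda(z)=\log\max(1,|z_1|,\dots,|z_d|)$. Then $h(z)=\int\lambda(\sigma z)\,d\sigma$ for $z\in\Qb^d$, and $\int\log|\sigma\alpha|\,d\sigma=0$ for $\alpha\in\Qb^\times$.

Let $Y$ be a smooth affine integral $K$-scheme and $t:Y\to\mathbf{A}^d_K$ a finite surjective morphism of degree $r$, with $d\geq1$. The $K[t]$-module $\mathcal{O}(Y)$ is projective, hence free. Write $\Nm$ for the norm along $t$, and $\lambda$ also for $\lambda\circ t$. For $y\in Y(\Qb)$ and $\sigma\in E_q$, a \emph{disc of radius $\rho\leq 1$ at $\sigma y$} is an analytic section of $t$ through $\sigma y$ over the open polydisc of radius $\rho$ centred at $\sigma t(y)$. On such a disc $\lambda$ is constant if $q$ is finite, and $\lambda\leq\lambda(\sigma y)+1$ if $q=\infty$.

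Fix $\iota:K\to\C_p$ and a positive integer multiple $R$ of $\log p$. Let $Y(R)$ be the affinoid $\{\lambda\leq R\}$ in $Y\otimes_\iota\C_p$.

{\bf Proposition 2.2.} \emph{Let $m,\eta,\delta,B>0$ and $B'\geq1$, and let $U$ be an analytic function on $Y(R)$. Suppose that
\[|U|\leq1,\qquad|\Nm(U)(0)|\geq e^{-\eta mr},\qquad R\Big(\frac{\delta^2}{2d}-\eta\Big)>B+2.\]
Let $\Sigma\subset Y(\Qb)$ be a $\Gal(\Qb/K)$-stable set of points at which $t$ is \'etale. Suppose that each $y\in\Sigma$ has $h(t(y))\leq B$ and has discs of radii $\rho(y,\sigma)$ at all the $\sigma y$, such that }:

i) \emph{$\int-\log\rho(y,\sigma)\,d\sigma\leq B'$.}

ii) \emph{For $\sigma$ in a set $E(y)\subset E_p$ of measure $\geq\delta$, one has $\sigma|K=\iota$, and at every point of the disc at $\sigma y$ either $\lambda>R$ or $|U|\leq e^{-m}$.}

\emph{Then a nonzero polynomial of degree $\leq drB'$ vanishes on $t(\Sigma)$.}

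\begin{proof} Suppose not. We may take $\Sigma$ finite. Let $k$ be a large integer. All implied constants are independent of $k$.

Let $b_1,\dots,b_r$ be a basis of $\mathcal{O}(Y)$ over $K[t]$. Since the $b_i$ are integral over $K[t]$, one has $\log|b_i|\leq c\lambda+c_q$ at all $\C_q$-points, with $c_q=0$ for almost all $q$. Consider the $N=r\binom{k+d}{d}$ functions $e_{\alpha,i}=t^\alpha b_i$, $|\alpha|\leq k$. Put $T=\lceil(k+c)/B'\rceil$.

--- \emph{No nonzero combination $g$ of the $e_{\alpha,i}$ vanishes to order $T$ on $\Sigma$ }:

As $\Sigma$ is Galois stable, we may take $g\in\mathcal{O}(Y)$. Then $\Nm(g)$ is a nonzero polynomial of degree $\leq r(k+c)$ vanishing to order $T$ on $t(\Sigma)$. By the Waldschmidt--Skoda inequality \cite{Wal}, if a nonzero polynomial of degree $D$ vanishes to order $T$ on a finite subset of $\C^d$, then one of degree $\leq dD/T$ vanishes on that subset. Here $dD/T\leq drB'$, contrary to assumption.

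Write $g[y,\beta]$ for the coefficient of $(t-t(y))^\beta$ in the Taylor series of $g$ at $y$. We can thus choose $N$ pairs $(y_\nu,\beta_\nu)$, with $y_\nu\in\Sigma$ and $|\beta_\nu|<T$, such that
\[\Delta=\det\big(e_{\alpha,i}[y_\nu,\beta_\nu]\big)\neq0.\]
Cauchy's inequalities give $\log|\sigma\Delta|\leq L(\sigma)$, where
\[L(\sigma)=\sum_\nu\big((k+c)\lambda(\sigma y_\nu)-T\log\rho(y_\nu,\sigma)+c_q\big)\]
for finite $q$, and where $(k+c)N+\log N!$ is added for $q=\infty$. Note that
\[\int L(\sigma)\,d\sigma\leq kN(B+2)+O(N\log N).\tag{1}\]
We improve this bound when $\sigma|K=\iota$.

--- \emph{A change of basis }:

Put $j=\lceil kR/m\rceil$ and expand
\[U^jb_i=\sum_{\beta,i'}c_{\beta,i,i'}\,t^\beta b_{i'}.\]
On the reduced affinoid $Y(R)$ the supremum norm is equivalent to the norm given by the basis $(b_i)$ (\cite{BGR}, 6.2.4). So $|c_{\beta,i,i'}|=O(e^{-R|\beta|})$, uniformly in $j$. Let $e'_{\alpha,i}$ be the part of degree $\leq k$ in this expansion of $U^je_{\alpha,i}$. The matrix expressing the $e'$ in terms of the $e$ is block triangular. It has $N/r$ diagonal blocks, each of determinant $\Nm(U)(0)^j$. So the determinant $\Delta'_\sigma$ formed with the $e'$ at the $(\sigma y_\nu,\beta_\nu)$ satisfies
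\[\log|\sigma\Delta|\leq\log|\Delta'_\sigma|+\eta RkN+O(N).\tag{2}\]

--- \emph{Size of the new basis }:

The term of index $\beta$ in $U^je_{\alpha,i}$ is $O(e^{(|\alpha|+c)\lambda+|\beta|(\lambda-R)})$. Hence $e'_{\alpha,i}=O(e^{(k+c)\lambda})$ everywhere. Where $\lambda>R$ or $|U|\leq e^{-m}$, one has more precisely
\[e'_{\alpha,i}=O\big(e^{(k+c)\lambda-R(k-|\alpha|)}\big).\tag{3}\]
If $\lambda>R$, this holds for each term with $|\beta|\leq k-|\alpha|$. If $\lambda\leq R$, it holds for each discarded term, and it holds for $U^je_{\alpha,i}$ itself because $|U^j|\leq e^{-kR}$.

--- \emph{Conclusion }:

Let $\delta_\sigma N$ be the number of $\nu$ with $\sigma\in E(y_\nu)$. In each term of the expansion of $\Delta'_\sigma$, the bound (3) applies to $\delta_\sigma N$ distinct indices $(\alpha,i)$. At most $Nd/k$ indices share a value of $|\alpha|$. So over any $\delta_\sigma N$ indices the sum of the $k-|\alpha|$ is at least
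\[\sum_{0\leq l<\delta_\sigma N}\Big(\frac{lk}{Nd}-1\Big)\geq\frac{\delta_\sigma^2kN}{2d}-2N.\]
With (2) and Cauchy's inequalities, this gives
\[\log|\sigma\Delta|\leq L(\sigma)-RkN\Big(\frac{\delta_\sigma^2}{2d}-\eta\Big)+O(N).\]
This holds trivially for the other $\sigma\in E_p$, where $\delta_\sigma=0$. The mean of $\delta_\sigma$ is $\geq\delta$, so that of $\delta_\sigma^2$ is $\geq\delta^2$. Apply the product formula and (1), divide by $kN$, and let $k\to\infty$. We get $R(\delta^2/2d-\eta)\leq B+2$, a contradiction.
\end{proof}

\section{Hodge--Tate weights}

3.1. We keep the notation of (1.5) and assume $d=\dim X\geq1$. Removing a proper closed subset does not change $\Pi$, so we may take $X$ affine, with a finite morphism $t:X\to\mathbf{A}^d$. One has $h(t(x))=O(1+h(x))$. It therefore suffices to find a nonzero polynomial in $t$, of degree $e^{O(B)}$, vanishing at the points in question with $h(t(x))\leq B$. For this we may replace $X$ by a connected finite \'etale covering, and $K$ by its field of constants. \emph{We thus assume that $\Pi$ is a pro-$p$-group with connected Zariski closure.}

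Let $\g=\Lie(\Pi)$, and let $\s\subset\g$ be the Lie algebra of the geometric monodromy. It is a semi-simple ideal. One has $\s=\s_\Q\otimes\Q_p$, where $\s_\Q$, the Lie algebra of the Zariski closure of the topological monodromy, is a sub-Hodge structure of $\End\,H^i(\mathcal{X}_x(\C),\Q)$ for every $x$ (\cite{Del}, 4.2). The group $\Pi$ normalizes each simple ideal of $\s$. As $\Lie(\Pi_x)+\s=\g$, the point $x$ is exceptional if and only if $\s\not\subset\Lie(\Pi_x)$.

Let $\wX\to X$ be the connected pro-finite \'etale $\Pi$-torsor. A point $\wx$ above $x$ identifies $V$ with the fibre at $x$. Let $M$ be a subquotient of a tensor power of the $\Pi$-module $\End(V)$. A point $\wx\in\wX(\Qb_p)$ gives a Hodge--Tate decomposition
\[M\otimes\C_p=\bigoplus_aM_a(\wx),\]
normalized so that $\Q_p(1)$ has weight $1$. By Liu--Zhu (\cite{LZ}, 1.3), the dimensions of the $M_a(\wx)$ depend only on the embedding $\iota:K\to\Qb_p$ below $\wx$. We speak of the weights of $M$ at $\iota$. A simple ideal of $\s$ is called \emph{active} if it has a nonzero weight at some $\iota$.

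{\bf Lemma 3.2.} 1) \emph{Under} a) \emph{or} b) \emph{of $(1.5)$, every simple ideal of $\s$ is active.}

2) \emph{In general, an algebraic class in $H^i(\mathcal{X}_x)$ which is killed by the active ideals is killed by $\s$.}

\begin{proof} Fix $\wx\in\wX(\Qb)$, and let $W=\bigoplus_j H^{i-j}(\mathcal{X}_x,\Omega^j)$, a graded $\Qb$-vector space. The Hodge decomposition identifies $W\otimes\C$ with Betti cohomology. For $\sigma\in E_p$, the Hodge--Tate decomposition \cite{Fal2} identifies $W\otimes_\sigma\C_p$ with $V\otimes\C_p$. Both respect the gradings up to sign, pull-backs, K\"unneth formulas, duality and cycle classes.

The geometric monodromy group is reductive, so it is determined by its invariants in the tensor spaces. By the global invariant cycle theorem (\cite{Del}, 4.1.1), these are the classes coming from smooth compactifications of the fibre powers of $\mathcal{X}$. So one graded Lie subalgebra $\s_W\subset\End(W)$ corresponds to $\s_\Q\otimes\C$ and to $\s\otimes\C_p$ under all these identifications.

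The Weil operator is a Cartan involution of $\s_\Q\otimes\mathbf{R}$. Hence a simple ideal of $\s_\Q\otimes\C$ concentrated in degree $0$ comes from a compact real factor. In case b) there is no such ideal, and 1) follows.

In general, let $\mathfrak{a}$ be a simple ideal of $\s_\Q$. The topological monodromy has infinite discrete image in $\mathrm{Aut}(\mathfrak{a}\otimes\mathbf{R})$, so $\mathfrak{a}\otimes\mathbf{R}$ is not compact. Thus some simple ideal $\mathfrak{c}$ of $\mathfrak{a}\otimes\Qb$ is not concentrated in degree $0$ after extension to $\C$.

Let $z$ be a class as in 2). Its image in $W$ is killed by every simple ideal of $\s_W$ not concentrated in degree $0$. So its Betti class is killed by $\mathfrak{c}$. Being rational, it is killed by all the Galois conjugates of $\mathfrak{c}$, hence by $\mathfrak{a}$. This proves 2).

In case a), the Mumford--Tate group of $\mathcal{X}_x$ normalizes $\mathfrak{c}$. Let $\mu$ be a representative over $\Qb$ of the conjugacy class of its Hodge cocharacter; it acts nontrivially on $\mathfrak{c}$. By Blasius (\cite{Bla}, 0.3), the $p$-adic comparison isomorphisms respect Hodge classes on abelian varieties, for every $\sigma\in E_p$. Hence the Hodge--Tate grading at $\sigma\wx$ is given, up to sign, by a conjugate of $\sigma(\mu)$. It is therefore nontrivial on $\mathfrak{c}\otimes_\sigma\C_p$. As $\sigma$ varies, these ideals run through all the simple ideals of $\mathfrak{a}\otimes\C_p$.
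\end{proof}

{\bf Lemma 3.3.} \emph{Let $\wx\in\wX(\Qb)$ and let $\chi$ be a one-dimensional $\Pi_x$-subquotient of a tensor power of $\End(V)$, of weight $a_\chi(\sigma)$ at $\sigma\wx$. Then $\int_{E_p}a_\chi(\sigma)\,d\sigma=0$.}

\begin{proof} Put $L=K(x)$. Near $1$ in $L_w^\times$, $w|p$, the character $\chi$ is the power $\pm a_w$ of the norm to $\Q_p$, where $a_w$ is its weight at $w$ and the sign is that of the reciprocity convention (\cite{Serre}, III). Let $z>1$ be an integer congruent to $1$ modulo a sufficiently divisible integer. The reciprocity law, applied to $z$, expresses $z^{\sum[L_w:\Q_p]a_w}$ as a product of values of $\chi^{\pm1}$ at Frobenius elements of places of good reduction. By the Weil conjectures these values have complex absolute value $1$. So the exponent is $0$.
\end{proof}

{\bf Lemma 3.4.} \emph{There is a finite list of irreducible $\Pi$-subquotients $M$ of exterior powers of $\End(V)$, each with two distinct weights at some $\iota$, with the following property. If $\Lie(\Pi_x)$ does not contain all the active ideals, then $\Pi_x$ stabilizes a line in one of the $M$.}

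\begin{proof} Let $\fh=\Lie(\Pi_x)$, of dimension $e$, and let $\fb\not\subset\fh$ be active. If $\fb$ normalized $\fh$, then $\fb\cap\fh$ would be a proper ideal of $\fb$, and $[\fb,\fh]\subset\fb\cap\fh=0$. Then $\Pi_x$ would act on $\fb$ through a finite group and all the weights of $\fb$ would vanish. So $\fb$ does not kill the $\Pi_x$-stable line $\wedge^e\fh$ of $P=\wedge^e\End(V)$.

The $\Pi$-module $P$ is the direct sum of $P^{\fb}$ and $\fb P$, and our line projects to a line of $\fb P$. Fix a composition series of $\fb P$. One of its factors $M$ contains a $\Pi_x$-stable line. As $\fb$ acts nontrivially on $M$, it embeds equivariantly into $\End(M)$. So $M$ has two distinct weights wherever $\fb$ has a nonzero one. There are finitely many pairs $(\fb,e)$.
\end{proof}

3.5. Fix such an $M$, a $\Pi$-stable lattice $M^\circ$ with norm $\|\cdot\|$, and an embedding $\iota$. Let $a$ be the least weight of $M$ at $\iota$. We recall how the projection to $M_a(\wx)$ varies with $\wx$. The sheaves $\Oh^+\subset\Oh$ are the completed structure sheaves of the pro-\'etale site \cite{Sch}.

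Work over the completion of $K$ at $\iota$. Let $\overline{X}$ be a smooth projective compactification of $X$ with normal crossings boundary. The local system $M^\vee$ is de Rham, and its filtered de Rham bundle is compatible with restriction to classical points (\cite{LZ}, 1.3, 3.9). By \cite{DLLZ}, 3.2.7, this bundle extends to a filtered bundle $D_{\mathrm{dR},\log}(M^\vee)$ on $\overline{X}$. Let $\mathcal{E}$ be its lowest nonzero graded piece, which is algebraic by GAGA. The Higgs field kills $\mathcal{E}$. So, by the Poincar\'e lemma (\emph{loc.cit.}, 2.4.2), the tautological period map sends $\mathcal{E}$ into $M^\vee\otimes\Oh(a)$ on the pro-Kummer \'etale site of $\overline{X}$. At a classical point of $X$ its image spans the dual of $M_a$.

Extend scalars to $\C_p$ and trivialize the twist. Finitely many algebraic generators of $\mathcal{E}|X$ then give linear maps $\varphi_j:M\to\Oh(\wX_{\C_p})$. Put $F(w,\wx)=\max_j|\varphi_j(w)(\wx)|$. For all $w\in M$ and all $\C_p$-points $\wx$ above $\iota$ :

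1) $\varphi_j(w)(\wx\gamma)=\varphi_j(\gamma w)(\wx)$ for $\gamma\in\Pi$.

2) If $x\in X(\Qb_p)$, then $F(w,\wx)=0$ if and only if $w\in\bigoplus_{b>a}M_b(\wx)$.

3) $F(w,\wx)\leq\|w\|\,e^{c(1+\lambda(x))}$, for a constant $c$.

For 3), note that the period map is bounded on each member of a finite affinoid covering of $\overline{X}$, by quasi-compactness. The generators have poles of finite order on the boundary. And since $t$ is finite, a local height for the boundary is $O(1+\lambda)$.

\section{Two lemmas}

The first lemma provides the discs required in (2.2). The second shows that periods are nearly constant on discs which are not much smaller.

{\bf Lemma 4.1.} \emph{There are a nonzero $D\in K[t]$ and a constant $c$ with the following property. Let $Y\to X$ be a finite \'etale Galois covering of degree $p^l$, and $y\in Y(\Qb)$ a point with $D(t(y))\neq0$. Then $t$ is \'etale at $y$, and $Y$ has discs at the $\sigma y$ whose radii satisfy}
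\[\int-\log\rho(y,\sigma)\,d\sigma\leq c\,(1+h(t(y)))+3l\log p.\]

\begin{proof} Choose $z\in\mathcal{O}(X)$ which generates $K(X)$ over $K(t)$ and is integral over $\mathcal{O}_K[t]$. Let $P$ be its minimal polynomial and $D$ the discriminant of $P$. Over $\{D\neq0\}$, the scheme $X$ is the \'etale hypersurface $\{P=0\}$. Let $x$ be the image of $y$. For a suitable $c_1$, the scheme $X$ has a disc at $\sigma x$ of radius
\[\epsilon_q\min(1,|\sigma D(t(x))|)^2e^{-c_1\lambda(\sigma x)},\]
where $\epsilon_\infty>0$ is a constant and $\epsilon_q=1$ for finite $q$. Indeed, $D$ does not vanish on this polydisc, which suffices for $q=\infty$. For finite $q$, apply Hensel's lemma to $P$. As $h(D(t(x)))=O(1+h(t(x)))$, the lemma holds for $Y=X$.

It remains to lift these discs. For $q=\infty$ they are simply connected. For finite $q$, the covering is a tower of $l$ cyclic coverings of degree $p$. Over a closed polydisc, each of them is obtained by extracting a $p$-th root of a unit $1+g$, where $|g|<1$ and $g$ vanishes at the centre. If $q\neq p$, the root exists. If $q=p$, it exists once the radius is divided by $p^3$. Exhaust the open polydisc by closed ones and proceed by induction on $l$.
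\end{proof}

{\bf Lemma 4.2.} \emph{Let $\mathbf{D}$ be an open polydisc of radius $\rho$ over $\C_p$, and $\widetilde{\mathbf{D}}\to\mathbf{D}$ a pro-finite \'etale Galois covering. Suppose that $\varphi\in\Oh^+(\widetilde{\mathbf{D}})$ is Galois invariant modulo $p^n$. Then $|\varphi(z)-\varphi(z')|\leq p^{2-n}$ for all $\C_p$-points $z,z'$ above the concentric polydisc of radius $p^{-n-1}\rho$.}

\begin{proof} Take $\mathbf{D}$ centred at $0$. Choose $\pi\in\C_p$ with $\rho/p\leq|\pi|<\rho$ and put $T_i=1+t_i/\pi$. The torus $\mathbf{T}=\{|T_i|=1,\ \forall\ i\}$ lies in $\mathbf{D}$, and $\varphi$ defines a section of $\Oh^+/p^n$ over $\mathbf{T}$.

Let $\widetilde{\mathbf{T}}$ be the perfectoid covering obtained by extracting all $p$-power roots of the $T_i$. The group $H^1(\widetilde{\mathbf{T}},\Oh^+)$ is almost zero (\cite{Sch}, 4.10). So $p\varphi$ is congruent modulo $p^n$ to an element
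\[g=\sum_{\alpha\in\Z[1/p]^d}g_\alpha T^\alpha\in\Oh^+(\widetilde{\mathbf{T}}),\]
which is invariant modulo $p^n$ under $\Gal(\widetilde{\mathbf{T}}/\mathbf{T})$. If $\alpha\notin\Z^d$, some element of this group multiplies $T^\alpha$ by a root of unity $\zeta$ of order $p$, and $|\zeta-1|\geq1/p$. So $|g_\alpha|\leq p^{1-n}$. Hence $|p\varphi-g_0|\leq p^{1-n}$, where $g_0=\sum_{\alpha\in\Z^d}g_\alpha T^\alpha$. On the smaller polydisc $|T_i-1|\leq p^{-n}$, so $g_0$ varies there by at most $p^{-n}$.
\end{proof}

\section{Stable lines}

{\bf Proposition 5.1.} \emph{Let $M$ be a member of the list $(3.4)$. For $B\geq1$, the points $x\in X(\Qb)$ such that $h(t(x))\leq B$ and $\Pi_x$ stabilizes a line of $M$ are zeros of a nonzero polynomial in $t$ of degree $e^{O(B)}$.}

\begin{proof} The implied constants depend only on $f,i,p,t$ and $M$. We may discard the zeros of the polynomial $D$ of (4.1). Let $S$ be the unit sphere of $M$. For each remaining $x$, choose a lift $\wx$ and a vector $w_x\in S$ spanning a $\Pi_x$-stable line.

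--- \emph{The periods of $w_x$ vanish at a positive proportion of the embeddings }:

Let $a(\iota)$ be the least weight of $M$ at $\iota$. It is at most the mean weight at $\iota$, and smaller for some $\iota$. By (3.3) applied to $\det M$, the integer $\sum_\iota a(\iota)$ is negative. Let $a_x(\sigma)$ be the weight of $\Q_pw_x$ at $\sigma\wx$. By (3.3) again,
\[\int_{E_p}\big(a_x(\sigma)-a(\sigma|K)\big)\,d\sigma\geq\frac1{[K:\Q]}.\]
The integrand is nonnegative and bounded independently of $x$. So there is a $\delta>0$, independent of $x$, such that for some $\iota$ the set
\[E(\wx)=\{\sigma\in E_p,\ \sigma|K=\iota,\ a_x(\sigma)>a(\iota)\}\]
has measure $\geq\delta$. It suffices to treat each $\iota$ separately. Fix one, and use the notation of (3.5). By (3.5), 2), one has $F(w_x,\sigma\wx)=0$ for $\sigma\in E(\wx)$.

Put $\eta=\delta^2/4d$.

--- \emph{On the fibre $t=0$ the periods are seldom small }:

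Let $\xi\in X(\Qb_p)$ be one of the finitely many points above $\iota$ with $t(\xi)=0$, and $\widetilde\xi$ a lift. For $w\in S$, the orbit $\Pi w$ spans $M$, since $M$ is irreducible. So one of the functions $\gamma\mapsto\varphi_j(\gamma w)(\widetilde\xi)$ is not identically zero on $\Pi$. It is a polynomial function, and the Zariski closure of $\Pi$ is connected. Hence it vanishes on no nonempty open subset of $\Pi$, and its zero set has Haar measure $0$.

For fixed $s>0$, the set $\{\gamma,\ F(\gamma w,\widetilde\xi)\leq s\}$ is locally constant as a function of $w$. By the compactness of $S$, there is an $s\in(0,1)$ such that this set has measure $\leq\eta/2$ for all $w\in S$ and all $\xi$.

--- \emph{Choice of the covering }:

Let $R$ be the least integer multiple of $\log p$ with $R\eta>B+2$. Let $\kappa$, and then $\nu$, be the least integers such that
\[\kappa\log p\geq c(1+R),\qquad\tfrac12\eta\nu\log p\geq\kappa\log p-\log s,\]
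with $c$ as in (3.5), 3). Put $n=\nu+2$. All these numbers are $O(B)$. Let $\Pi_n$ be the kernel of the action of $\Pi$ on $M^\circ/p^nM^\circ$, and let $Y=\wX/\Pi_n$. The degree $r$ of $t:Y\to\mathbf{A}^d$ is $e^{O(B)}$.

The sphere $S$ is covered by $e^{O(B)}$ closed balls of radius $p^{-\nu}$. Multiplying the resulting polynomials together, we may therefore fix $w\in S$ and consider only the $x$ with $\|w_x-w\|\leq p^{-\nu}$. Let $\Sigma\subset Y(\Qb)$ consist of the images of the corresponding $\wx$ and of their conjugates over $K$. A conjugate of $\wx$ has the same vector $w_x$, and its set $E$ is a translate of $E(\wx)$.

Above $Y(R)$, the functions $\psi_j=p^\kappa\varphi_j(w)$ are bounded by $1$ and are $\Pi_n$-invariant modulo $p^n$, by (3.5), 1) and 3). So
\[\Phi=\max(p^{-\nu},\max_j|\psi_j|)\]
is a well defined function on the $\C_p$-points of $Y(R)$. The mean of $-\log\Phi$ on the fibre of $Y$ above any $\xi$ is at most
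\[\kappa\log p-\log s+\tfrac12\eta\nu\log p\leq\eta\nu\log p.\tag{4}\]

--- \emph{Construction of $U$ }:

The affinoid $Y(R)$ has a pro-finite \'etale covering which is affinoid perfectoid and which maps to $\wX$ (\cite{Sch}, proof of 4.8). On this covering, $\Oh^+$ is the $p$-adic completion of the union of the rings $\mathcal{O}^+$ at finite level (\emph{loc.cit.}, 4.10). So there are a finite \'etale covering $Z\to Y(R)$, which we may take of constant degree $e$, and functions $u_j\in\mathcal{O}^+(Z)$ with $|u_j-\psi_j|\leq p^{-\nu}$.

Put $u=p^\nu c_0+\sum c_ju_j$, with $c_j\in\mathcal{O}_{\C_p}$. Then $|u|\leq\Phi$ on $Z$. The residue field of $\C_p$ being infinite, we can choose the $c_j$ so that $|u|=\Phi$ at the finitely many points of $Z$ where $t=0$. Let
\[U=\Nm_{Z/Y(R)}(u),\qquad m=e\nu\log p.\]
Then $|U|\leq\Phi^e\leq1$, and $|U|=\Phi^e$ where $t=0$. As $Y\to X$ is \'etale, (4) gives $|\Nm(U)(0)|\geq\exp(-\eta mr)$. We have no bound for $e$, but the conclusion of (2.2) does not involve $m$.

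--- \emph{Choice of the discs }:

Take the discs of (4.1), and divide their radii by $p^{n+1}$ when $q=p$. Then (2.2), i) holds with $B'=O(B)$. Let $y\in\Sigma$ be the image of $\wx$, and let $\sigma\in E(\wx)$. If $\lambda(\sigma y)>R$, then $\lambda>R$ on the disc. Otherwise the disc of (4.1) lies in $Y(R)$, and
\[|\psi_j(\sigma\wx)|=|p^\kappa\varphi_j(w-w_x)(\sigma\wx)|\leq p^{-\nu}.\]
By (4.2), one has $|\psi_j|\leq p^{-\nu}$ at every point above the smaller disc. So $|U|\leq\exp(-m)$ on that disc, and (2.2), ii) holds.

By (2.2), a nonzero polynomial of degree $\leq drB'=e^{O(B)}$ vanishes on $t(\Sigma)$.
\end{proof}

5.2. \emph{Proof of Theorem} 1.5.

By (3.4) and (5.1), the points of height $\leq B$ such that $\Lie(\Pi_x)$ misses an active ideal lie on a hypersurface of the required kind. Under a) or b), these are all the exceptional points (3.2), 1). In general, $\Pi_x$ acts virtually by scalars on each algebraic class of $\mathcal{X}_x$. So such a class is killed by every simple ideal of $\s$ contained in $\Lie(\Pi_x)$. Off the hypersurface it is therefore killed by $\s$ (3.2), 2), and its orbit under the geometric monodromy is finite.
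\hfill$\square$

\section{Inertia}

In this section $V=V_pA$, and $\mathfrak{i}\subset\g_A$ is the span of the Lie algebras of the inertia groups above $p$. It is stable under $\Gamma_p$, hence is an ideal. Neither $\mathfrak{i}$ nor $\g_A$ changes under a finite extension of $K$, and $\g_A$ is reductive \cite{Fal}.

{\bf Lemma 6.1.} \emph{If $\mathfrak{i}\neq\g_A$, then $[\g_A,\g_A]$ has a simple ideal $\fb$ which, after a finite extension of $K$, commutes with all the inertia groups above $p$.}

\begin{proof} Suppose that $\mathfrak{i}$ contains $[\g_A,\g_A]$. Then an open subgroup of $\Gamma_p$ has a quotient $\Z_p$ in which inertia above $p$ is finite, hence trivial. A $\Z_p$-extension is unramified outside $p$, so this contradicts the finiteness of the class number.

Thus some simple ideal $\fb$ is not contained in $\mathfrak{i}$, and $[\fb,\mathfrak{i}]=0$. Enlarge $K$ so that $\Gamma_p$ normalizes $\fb$ and has torsion-free image in $\mathrm{Aut}(\fb)$. The inertia groups above $p$ have finite, hence trivial, image there.
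\end{proof}

Assume from now on that such a $\fb$ exists, and that $A$ is semi-stable over $K$. Choose a finite extension $F$ of $\Q_p$, of degree $r$ say, such that $\fb\otimes F$ contains a copy of $\mathfrak{sl}_2$. This gives an action of $\mathrm{SL}_2(F)$ on $V\otimes F$ which commutes with inertia above $p$. Let $g_n$ be the image of $\mathrm{diag}(p^n,p^{-n})$, $n\geq0$. Identify $T_p(A^r)$ with $T_pA\otimes\mathcal{O}_F$. The lattice
\[\Lambda_n=g_n(T_pA\otimes\mathcal{O}_F)\]
is the Tate module of an abelian variety $A_n$ over $\Qb$, related to $A^r$ by a $p$-power quasi-isogeny. Put
\[\fb_n=\{\xi\in\fb,\ \xi\Lambda_n\subset\Lambda_n\}.\]

{\bf Lemma 6.2.} 1) \emph{All the $A_n$ have the same stable Faltings height.}

2) \emph{A lattice of $\fb$ equals $\fb_n$ for only finitely many $n$.}

\begin{proof} 1) Let $L\supset K$ be a number field over which $A^r\to A_n$ is defined. As in \cite{Fal}, Lemma 5, the difference of the heights is the sum of an archimedean term and of terms at the places $w|p$. The first is half the logarithm of the degree. It vanishes because $\det g_n=1$. The term at $w$ measures the relative volume of the Lie algebras of the two N\'eron models, as lattices in $\Lie(A^r)\otimes L_w$.

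Work over the completed maximal unramified extension of $L_w$. These lattices are the Lie algebras of the formal groups of the N\'eron models, which are connected $p$-divisible groups by semi-stability. Their Tate modules are $\Lambda_0\cap V^0$ and $\Lambda_n\cap V^0$, for one subspace $V^0\subset V\otimes F$.

Inertia acts unipotently on $(V\otimes F)/V^0$. And $V^0$ has no nonzero quotient with trivial action, by the full faithfulness of the Tate module (\cite{Tate}, Theorem 4). So $V^0$ is the smallest inertia-stable subspace with unipotent quotient. It is therefore stable under $\mathrm{SL}_2(F)$.

By full faithfulness again, $\mathrm{SL}_2(F)$ acts by quasi-isogenies on the formal group of $A^r$, and $g_n$ carries the first Lie lattice onto the second. The group $\mathrm{SL}_2(F)$ is perfect, so it acts on the Lie algebra with determinant $1$. The two volumes are equal.

2) Conjugation by $g_n^{-1}$ has the eigenvalue $p^{-2n}$ on $\fb\otimes F$, and its eigenspaces do not depend on $n\geq1$. As $\fb$ spans $\fb\otimes F$, there is a $\xi\in\fb$ such that $g_n^{-1}\xi g_n$ tends to infinity. A given lattice of $\fb$ contains a nonzero multiple of $\xi$, and this multiple lies in only finitely many $\fb_n$.
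\end{proof}

6.3. \emph{Proof of Theorem} 1.2.

Suppose that $\mathfrak{i}\neq\g_A$, and keep the notation above. By Zarhin's trick, $B_n=(A_n\times A_n^\vee)^4$ has a principal polarization. With a level $3$ structure it defines a $\Qb$-point $x_n$ of a fixed Siegel moduli space. Duality preserves the Faltings height \cite{Ray}, and bounded Faltings height implies bounded Weil height, with no condition on the degree \cite{Paz}. So the $x_n$ have bounded height (6.2), 1).

The isogeny between $B_n$ and $A^{8r}$ identifies the Lie algebra of the Galois action on $V_pB_n$ with $\g_A$. This identification is intrinsic, since it matches the logarithms of the Galois elements near $1$. The elements of $\fb$ which preserve $T_pB_n$ form the lattice $\fb_n$. Hence $\fb_n$ depends only on $x_n$, and by (6.2), 2) the set of the $x_n$ is infinite.

Let $X$ be the smooth locus of a component of positive dimension of its Zariski closure. Enlarge $K$ so that $X$ is defined over it. Apply (1.5), a) to the universal abelian scheme on $X$ : infinitely many $x_n$ lie in $X$ and are not exceptional. We keep only these $n$. After passing to a finite \'etale covering, we may assume that the Zariski closure of $\Pi$ is connected. Here we let $\Pi$ act on the Tate module $\Lambda$ of the family, and write $\g=\Lie(\Pi)$.

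A lift $\wx_n$ identifies $T_pB_n$ with $\Lambda$. As $x_n$ is not exceptional, it gives an isomorphism $\theta_n:\g_A\to\g$, and
\[\theta_n(\fb_n)=\theta_n(\fb)\cap\End(\Lambda).\tag{5}\]
The algebra $\g$ has finitely many non-abelian simple ideals. So we may assume that $\fb'=\theta_n(\fb)$ is independent of $n$.

--- \emph{The ideal $\fb'$ commutes with $\s$ }:

At $x_n$, all the inertia groups above $p$ act on $\fb'$ through finite groups. So $\fb'$ has only the weight $0$, at every $\iota$. By (3.2), 1) it is not contained in $\s$. Hence $[\fb',\s]=0$.

--- \emph{The isomorphism $\theta_n:\fb\to\fb'$ is independent of $n$ }:

The geometric monodromy has finite image in $\mathrm{Aut}(\fb')$. So the Galois actions on $\fb'$ at $\wx_n$ and at $\wx_{n'}$ agree on an open subgroup. Therefore the automorphism $\alpha=\theta_n^{-1}\theta_{n'}$ of $\fb$ commutes with an open subgroup of $\Gamma_p$, hence with $\mathrm{ad}(\fb)$. Then $\mathrm{ad}(\alpha\xi)=\alpha\,\mathrm{ad}(\xi)\alpha^{-1}=\mathrm{ad}(\xi)$ for all $\xi\in\fb$, and $\alpha=1$.

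By (5), the lattice $\fb_n$ is now the same for infinitely many $n$. This contradicts (6.2), 2). So $\mathfrak{i}=\g_A$.

A quotient of $\Gamma_p$ in which inertia above $p$ is finite thus has Lie algebra $0$, and is finite. By Sen \cite{Sen}, a $\Q_p$-subgroup which contains the Hodge--Tate cocharacter at a place contains an open subgroup of inertia at that place. The last assertion follows.
\hfill$\square$

6.4. \emph{Proof of Corollary} 1.3.

We may enlarge $K$, so that $A$ is semi-stable and all the $\Gamma_p$ have connected Zariski closure (Serre). Let $N$ be the closed subgroup of $\Gamma=\Gal(K(A_{\mathrm{tors}})/K)\subset\prod_p\Gamma_p$ generated by all the inertia groups.

Wild inertia above $p$ acts trivially on $T_\ell A$ for $\ell\neq p$, and its image in $\Gamma_p$ has finite index in that of inertia. So, by (1.2), $N$ contains an open normal subgroup of each factor $\Gamma_p$.

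Let $p$ be large, and in particular $p\geq 5$, unramified in $K$ and prime to the places of bad reduction. By Wintenberger (\cite{Win}, Th\'eor\`emes 1 and 2), the Zariski closure of $\Gamma_p$ in $\mathrm{GL}(T_pA)$ is reductive over $\Z_p$, and $\Gamma_p$ contains the image $S_p$ of $\prod_j\mathcal{G}_j(\Z_p)$. Here the $\mathcal{G}_j$ are the simple factors of the simply connected covering of the derived group. The quotient $\Gamma_p/S_p$ is abelian.

Fix $j$. By (1.2) and \cite{Sen}, at some place above $p$ the crystalline representation $\Lie(\mathcal{G}_j)$ has a nonzero weight. Its weights lie in $[-1,1]$, so by Fontaine--Laffaille \cite{FL} they are determined by the action of inertia modulo $p$. Thus some element of inertia acts nontrivially on $\Lie(\mathcal{G}_j)/p$, and its commutators with $\mathcal{G}_j(\Z_p)$ are not all central modulo $p$. For large $p$, the group $\mathcal{G}_j(\Z_p)$ is topologically perfect, and is an extension of the quasi-simple group $\mathcal{G}_j(\mathbf{F}_p)$ by a pro-$p$-group. So these commutators generate it as a closed normal subgroup. Hence $S_p\subset N$.

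It follows that $\Gamma/N$ has an open abelian subgroup. This subgroup is the Galois group of an abelian extension of a number field which is unramified at all finite places. So it is finite, and so is $\Gamma/N$.
\hfill$\square$

\end{document}
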